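# Log canonical singularities are perfectoid pure for almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that log canonical singularities in characteristic zero have perfectoid pure models at all large primes, and that Du Bois singularities have perfectoid injective models. We deduce that projective Calabi–Yau varieties have perfectoid split models at almost all primes. This proves Yoshikawa's mixed-characteristic analogue of the weak ordinarity conjecture, previously known for hypersurfaces. We also show that for all large $p$, the $+$-test ideals of a polynomial equal its multiplier ideals at every exponent simultaneously.

## 1. Introduction

### 1.1. The problem and previous results

Let $(R,\mathfrak n)$ be a Noetherian local ring of residue characteristic $p$. It is *perfectoid pure* if it has a pure map to a perfectoid ring. It is *perfectoid injective* if it has a map to a perfectoid ring that is injective on every $H^i_{\mathfrak n}$ [BMP2]. A quasi-compact separated scheme $X$ is *perfectoid split* if there is an affine map $u:X'\to X$ such that the $p$-adic completion of $X'$ is perfectoid and $\mathcal O_X\to u_*\mathcal O_{X'}$ is a filtered colimit of split maps [IY].

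These notions are analogues of $F$-purity, $F$-injectivity and $F$-splitting. Log canonical and Du Bois singularities are conjectured to have $F$-pure and $F$-injective reductions, respectively, at a dense set of primes. These conjectures are tied to the weak ordinarity conjecture [MuS, BST]. Supersingular elliptic curves show that "dense" cannot be replaced by "almost all". Yoshikawa proposed the following analogue. Calabi–Yau varieties are projective in this paper.

**Conjecture** ([Y3, Conjecture 1.2]). *Let $S$ be smooth and dominant over $\mathbb Z$, and let $X\to S$ be a smooth proper family of Calabi–Yau varieties. Then $X\times_S\operatorname{Spec}\mathcal O_{S,\mathfrak p}$ is perfectoid split for a Zariski-dense set of closed points $\mathfrak p\in S$.*

The best previous results that I know are the following.

- Perfectoid injective rings have Du Bois generic fibre, and normal $\mathbb Q$-Gorenstein perfectoid pure rings have log canonical generic fibre [BMP2, Theorem C].
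- A complete intersection is perfectoid pure if its reduction modulo $p$ is $F$-pure [BMP2], or more generally quasi-$F$-split [Y1].
- Yoshikawa proved his conjecture for hypersurfaces [Y3], after treating Fermat hypersurfaces in [Y2]. Elliptic curves and canonical lifts of ordinary abelian varieties are treated in [IY]. Results on the weaker lim-perfectoid splitting of surfaces appear in [BD].
- Test ideals agree with multiplier ideals for a *fixed* exponent when $p$ is large in terms of that exponent [HY, MaS]. For $+$-thresholds of special hypersurfaces, see [BJ+, DH].

### 1.2. New results

Let $\Lambda$ be a finitely generated domain of characteristic zero with fraction field $K$. To *shrink* $\Lambda$ is to invert a nonzero element.

For an integer $c\ge2$, a *$c$-point* of $\Lambda$ is a map $\Lambda\to W(k)\subset V$. Here $V$ is a complete discrete valuation ring of characteristic zero, with perfect residue field $k$ of characteristic $p$, whose absolute ramification index $e$ satisfies
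$$ce\le p-1.$$
The main case is $\Lambda=\mathbb Z[1/n]$ and $V=\mathbb Z_p$ with $p$ large.

**Theorem A.** *Let $R$ be a finitely generated $\Lambda$-algebra. After shrinking $\Lambda$, there is a $c$ such that the following hold for every $c$-point $V$ and every maximal ideal $\mathfrak n\ni p$ of $R_V$.*

1. *If $R_K$ is Du Bois, then $(R_V)_{\mathfrak n}$ is perfectoid injective.*
2. *If $R_K$ is normal and $(\operatorname{Spec}R_K,\Theta)$ is log canonical for some effective $\mathbb Q$-divisor $\Theta$, then $(R_V)_{\mathfrak n}$ is perfectoid pure.*

This is a converse to the generic-fibre statements of [BMP2]. The singularities need not be isolated, Cohen–Macaulay or $\mathbb Q$-Gorenstein.

**Theorem B.**

1. *Yoshikawa's conjecture is true. Its conclusion holds at every closed point of a dense open subset of $S$.*
2. *Let $X$ be projective over $\Lambda$. Suppose $X_K$ is normal, $\Theta\ge0$, the pair $(X_K,\Theta)$ is log canonical, and $K_{X_K}+\Theta\sim_{\mathbb Q}0$. After shrinking $\Lambda$, there is a $c$ such that $X_V$ is perfectoid split for every $c$-point $V$.*

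Let $\widehat A$ be the completion of $V[x_1,\dots,x_N]$ at a maximal ideal $\mathfrak n\ni p$. Let $B$ be the $p$-completion of its absolute integral closure. For rational $s\ge0$, the $+$-test ideal is
$$\tau_+(f^s)=\operatorname{Ann}_{\widehat A}\ker\Big(H^{N+1}_{\mathfrak n}(\widehat A)\xrightarrow{\,f^s\,}H^{N+1}_{\mathfrak n}(B)\Big).$$
The plus-pure threshold is $\operatorname{ppt}(f)=\sup\{s:\tau_+(f^s)=\widehat A\}$. We define multiplier ideals $\mathcal J(f^s)$ over $\Lambda$ by spreading out a log resolution.

**Theorem C.** *Let $f\in\Lambda[x_1,\dots,x_N]$ be nonconstant. After shrinking $\Lambda$, there is a $c$ such that*
$$\tau_+(f^s)=\mathcal J(f^s)\widehat A\qquad\text{for all rational }s\ge0,$$
*for every $c$-point $V$ and every $\mathfrak n$. In particular, if $0\ne f\in\mathbb Z[x_1,\dots,x_N]$ vanishes at the origin, then*
$$\operatorname{ppt}\big(f\in\mathbb Z_p[[x_1,\dots,x_N]]\big)=\operatorname{lct}_0(f)\qquad\text{for all but finitely many }p.$$

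The ramification bound has the right order of magnitude. For $p\equiv2\pmod3$ and $V=\mathbb Z_p[p^{1/p}]$, so that $e=p$, the polynomial $x^3+y^3+z^3$ has threshold $1-1/p$ and its hypersurface is not perfectoid pure [BJ+, §3]. Unlike [Y3], we give no explicit list of the excluded primes.

### 1.3. The idea

Our argument is in the spirit of the mechanism exploited by Benozzo, Jagathese, Pandey, Ramírez-Moreno, Schwede and Sridhar [BJ+]. A containment $f^a\in(x_1^{p^n},\dots,x_N^{p^n})$ modulo $p$ gives only
$$f^{a/p^n}\in(p^{1/p^n},x_1,\dots,x_N)B.$$
The fractional power of $p$ is absorbed by the maximal ideal if the base is sufficiently ramified. Over an unramified base it can keep the threshold above its value in characteristic $p$.

A similar phenomenon occurs in local cohomology. A class killed by Frobenius in characteristic $p$ may become divisible by a fractional power of $p$ on a perfectoid cover. We bound the exponent by
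$$\frac cp+\frac c{p^2}+\cdots=\frac c{p-1},$$
with $c$ independent of $p$. The reason is that after each application of Frobenius, the leading term of the class gives a horizontal section for a Gauss–Manin connection. Nonzero horizontal sections are detected in a bounded part of the Hodge filtration.

The successive losses are a cohomological counterpart of Yoshikawa's splitting-order sequence [Y2]. The connection replaces the differentiation of equations in [BSi, Y3].

## 2. The injectivity theorem

Quotients of complexes are derived. Local cohomology at an ideal containing $p$ is unchanged by derived $p$-completion, so we often suppress that completion.

### 2.1. Perfectoidization

Let $B$ be a perfectoid algebra over a ring $A$. For an affine $A$-scheme $Z=\operatorname{Spec}T$, put $\mathcal O_B(Z)=(T\widehat\otimes_AB)_{\rm perfd}$. Extend this to separated schemes of finite type by Zariski descent. We use the following facts from [BS, Theorem 7.4 and §8].

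- **(F1)** $\mathcal O_B(Z)$ is the completed Frobenius colimit of prismatic cohomology, reduced modulo the ideal of the prism. It commutes with $p$-completed base change in $B$.
- **(F2)** If $Z$ is closed in $\operatorname{Spec}A$, then $\mathcal O_B(Z)$ is a perfectoid ring and a quotient of $B$.
- **(F3)** If a finite map $T\to T'$ of $B$-algebras is an isomorphism after inverting $g\in T$, it induces an isomorphism on the fibres of $T_{\rm perfd}\to(T/g)_{\rm perfd}$ and $T'_{\rm perfd}\to(T'/g)_{\rm perfd}$.

Perfectoid rings are reduced. Products and $p$-completed localizations of perfectoid rings are perfectoid [CS, §2.1].

### 2.2. Statement

Fix a projective morphism $Y\to\mathbb A^N_\Lambda$ with $Y$ smooth over $\Lambda$. Fix a relative simple normal crossings divisor $E=\sum E_a$ on $Y$, possibly empty. Put $E_I=\bigcap_{a\in I}E_a$ and $E_\emptyset=Y$.

For a contravariant functor $\mathcal F$ with values in complexes, let $\mathcal F(Y,E)$ be the total fibre of the cube $I\mapsto\mathcal F(E_I)$. Put $\Omega^l=\Omega^l_{Y/\Lambda}(\log E)(-E)$. The sequence
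$$0\to\Omega^\bullet\to\Omega^\bullet_{Y/\Lambda}\to\bigoplus_{|I|=1}\Omega^\bullet_{E_I/\Lambda}\to\bigoplus_{|I|=2}\Omega^\bullet_{E_I/\Lambda}\to\cdots\tag{2.1}$$
is exact, since in étale coordinates it is a tensor product of one-variable sequences. In particular, the functor $R\Gamma(-,\mathcal O)$ gives
$$\mathcal C=R\Gamma(Y,\mathcal O_Y(-E)).$$

Let $V$ be a $c$-point with $k$ algebraically closed. Put $W=W(k)$ and $A=W[x_1,\dots,x_N]$, and base change $Y$, $E$ and $\mathcal C$ to $W$. Let $\mathfrak m\ni p$ be a maximal ideal of $A$. Translate the coordinates so that
$$\mathfrak m=(p,x_1-1,\dots,x_N-1).$$
Let $A_\infty$ be the $p$-completion of $V^+[x_1^{1/p^\infty},\dots,x_N^{1/p^\infty}]$, where $V^+$ is an absolute integral closure of $V$. Put $\mathcal C_\infty=\mathcal O_{A_\infty}(Y,E)$.

**Theorem 2.1.** *After shrinking $\Lambda$, there is a $c$ such that*
$$H^i_{\mathfrak m}(\mathcal C)\otimes_WV\longrightarrow H^i_{\mathfrak m}(\mathcal C_\infty)$$
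*is injective for all such $V$, all $\mathfrak m$ and all $i$.*

Sections 3 and 4 prove this theorem. Section 5 deduces Theorems A–C.

## 3. A uniform bound for horizontal classes

We first work over $\Lambda$, writing $A=\Lambda[x_1,\dots,x_N]$. Let $D=\Lambda\langle x,\partial\rangle$ be the Weyl algebra, with its order filtration $F_\bullet$.

Let $\mathcal P$ be the divided power envelope of the diagonal of $\mathbb A^N\times\mathbb A^N$. Use coordinates $y$ on the first factor and $x$ on the second, and put $z=x-y$. Then $\mathcal P$ is free over either factor, with basis the divided monomials $z^{[\alpha]}$. It has two commuting left $D$-module structures. The first is given by $y_j$ and $\partial/\partial y_j$. The second is given by $x_j$ and $\nabla_j=\partial/\partial x_j$.

Let $Z$ be smooth over $\Lambda$, with a map $y:Z\to\mathbb A^N$. Using the first structure, form
$$\Omega_Z^\bullet\langle z\rangle=\Omega^\bullet_{Z/\Lambda}\otimes_A\mathcal P,\qquad dz_j=-dy_j.$$
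This is the de Rham complex, relative to $\mathbb A^N$, of the divided power envelope of the graph of $y$. The second structure makes it a complex of $A$-modules with connection $\nabla$.

Let $\operatorname{Fil}^n$ be spanned by the $\Omega_Z^lz^{[\alpha]}$ with $l+|\alpha|\ge n$. Its graded piece $\operatorname{gr}^n$ is the Koszul complex computing $L\Omega^n_{Z/A}[-n]$. By (2.1), the total fibre of these filtered complexes is
$$\mathrm{dR}=R\Gamma(Y,\Omega^\bullet\langle z\rangle).$$
These constructions commute with base change and with translation of coordinates.

**Proposition 3.1.** *After shrinking $\Lambda$, there is a $c\ge2$ with the following properties. Base change along any map $\Lambda\to W(k)$ with $k$ algebraically closed, and let $\mathfrak m\ni p$ be a maximal ideal of $W(k)[x]$. Then for all $i$ and all integers $a<b$:*

1. *$H^i_{\mathfrak m}(\operatorname{gr}^a\mathrm{dR})$ is $p$-divisible.*
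2. *$H^i_{\mathfrak m}(\operatorname{Fil}^a\mathrm{dR}/\operatorname{Fil}^b)\to H^i_{\mathfrak m}(\operatorname{gr}^a\mathrm{dR})$ is surjective.*
3. *A nonzero class in $H^i_{\mathfrak m}(\mathrm{dR}/p)$ that is killed by all $\nabla_j$ has nonzero image in $H^i_{\mathfrak m}\big((\mathrm{dR}/\operatorname{Fil}^c)/p\big)$.*

In (3), the $\nabla_j$ act on local cohomology because they are linear over $k[x_1^p,\dots,x_N^p]$.

*Proof.* **Step 1: a finite model.** Shrink $\Lambda$ so that it is regular. Use a finite affine cover of $Y$ to form the filtered complex of right $D$-modules
$$G=R\Gamma(Y,\Omega^\bullet\otimes_AD),\qquad F_n(\Omega^l\otimes D)=\Omega^l\otimes F_{n+l}D.$$
Its de Rham differential is $\alpha\otimes\theta\mapsto d\alpha\otimes\theta+\sum_jdy_j\wedge\alpha\otimes\partial_j\theta$.

A tilde will denote the Rees construction, with parameter $\hbar$. The complex $\widetilde G$ is an iterated extension of shifts of the complexes $R\Gamma(Y,\Omega^l)\otimes_A\widetilde D$. These are perfect, because $Y$ is proper over the regular ring $A$. Represent $\widetilde G$ by a bounded complex of finitely generated graded projective modules. Its $\widetilde D$-dual is the Rees complex $\widetilde Q$ of a filtered complex $Q$ of left $D$-modules.

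Filter $\mathcal P$ by divided powers, with the convention $F_{-n}=\operatorname{Fil}^n$. The terms of $\widetilde G$ are induced from $A$, and $\widetilde{\mathcal P}$ is $A$-flat. So their tensor product over $\widetilde D$ is already derived, and
$$\mathrm{dR}=G\otimes_D\mathcal P\simeq\operatorname{Hom}_D(Q,\mathcal P)\tag{3.1}$$
as filtered complexes with connection. All terms are $\Lambda$-flat, so this remains true after base change.

**Step 2: strictness.** Choose an embedding $K\subset\mathbb C$. Then $G_{\mathbb C}$ is the filtered direct image of $\Omega^\bullet\otimes\mathcal D_Y$. Up to shifts, the filtered dual of this last complex is $\Omega^\bullet_Y(\log E)\otimes\mathcal D_Y$, which is a filtered resolution of the mixed Hodge module $\omega_Y(*E)$ [Sa2, 3.11; MP, §3].

Filtered duality commutes with projective direct image [Sa1, §§2.4–2.5]. Projective direct images of mixed Hodge modules are strict [Sa2, Theorem 2.14]. Hence $Q_{\mathbb C}$ is strict, which means that $H^*(\widetilde Q)\otimes\mathbb C$ has no $\hbar$-torsion.

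The ring $\widetilde D$ is Noetherian. So after shrinking, $H^*(\widetilde Q)$ has no $\hbar$-torsion. The modules $\mathcal M^i=H^i(Q)$ then have good filtrations, and
$$H^i(F_bQ/F_aQ)=F_b\mathcal M^i/F_a\mathcal M^i.\tag{3.2}$$
Apply generic freeness over the polynomial ring $\operatorname{gr}D$. After shrinking again, every $\operatorname{gr}\mathcal M^i$ is $\Lambda$-flat. Thus $\mathcal M^i$ and (3.2) commute with every base change.

Choose $c\ge2$ so that $F_{c-1}\mathcal M^i$ generates $\mathcal M^i$ over $D$ for all $i$.

**Step 3: proof of (1) and (2).** Base change to $W(k)$. Evaluation at $z=0$ gives a map
$$\operatorname{Hom}_D(Q,\mathcal P)\to\operatorname{Hom}_A(Q,A).$$
It carries $\nabla_j$ to the dual connection
$$(\nabla_jh)(m)=\partial_j(h(m))-h(\partial_jm).\tag{3.3}$$
Under this evaluation, $z^{[\alpha]}$ and $(-\partial)^\alpha$ are dual bases. Checking on filtered free modules and passing to summands, we obtain
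$$\operatorname{Fil}^a\mathrm{dR}/\operatorname{Fil}^b\simeq\operatorname{Hom}_A(F_{b-1}Q/F_{a-1}Q,A).\tag{3.4}$$
The quotients on the right are complexes of finite projective $A$-modules.

The module $\mathbb E=H^{N+1}_{\mathfrak m}(A)$ is injective. By (3.2) and (3.4),
$$H^i_{\mathfrak m}(\operatorname{Fil}^a\mathrm{dR}/\operatorname{Fil}^b)=\operatorname{Hom}_A\big(F_{b-1}\mathcal M^{N+1-i}/F_{a-1}\mathcal M^{N+1-i},\mathbb E\big).$$
Assertion (1) is dual to the absence of $p$-torsion in $\operatorname{gr}_a\mathcal M$. Assertion (2) is dual to the inclusion $\operatorname{gr}_a\mathcal M\subset F_{b-1}\mathcal M/F_{a-1}\mathcal M$.

**Step 4: proof of (3).** Use bars for reduction modulo $p$, and put $\mathbb E_0=H^N_{\mathfrak m}(\bar A)$. The coinduced $\bar D$-module $\operatorname{Hom}_{\bar A}(\bar D,\mathbb E_0)$ is injective.

By the dual bases above, $\mathcal I=\bar{\mathcal P}\otimes_{\bar A}\mathbb E_0$ is its submodule of elements killed by a power of $(\partial_1^p,\dots,\partial_N^p)$. These generators are central, and $\bar D$ is finite over the central subring $k[x^p,\partial^p]$. The Artin–Rees lemma and Baer's criterion therefore show that $\mathcal I$ is injective. Now (3.1) gives
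$$H^i_{\mathfrak m}(\mathrm{dR}/p)=\operatorname{Hom}_{\bar D}(\bar{\mathcal M}^{N-i},\mathcal I)\subset\operatorname{Hom}_{\bar A}(\bar{\mathcal M}^{N-i},\mathbb E_0).$$

By (3.3), a horizontal class is a $\bar D$-linear map $\bar{\mathcal M}^{N-i}\to\mathbb E_0$. By (3.4) with $a\ll0$, its image modulo $\operatorname{Fil}^c$ is its restriction to $F_{c-1}\bar{\mathcal M}^{N-i}$. That submodule generates, so the restriction of a nonzero horizontal class is nonzero. ∎

## 4. Proof of the injectivity theorem

Take $c$ from Proposition 3.1 and use the notation of §2.2. In particular, $2\le c\le p-1$.

### 4.1. Prismatic cohomology

Put $q=1+t$ and $\xi=1+q+\dots+q^{p-1}$. Then
$$q^p-1=t\xi,\qquad\xi\equiv t^{p-1}\pmod p,\qquad W[[t]]/\xi=W[\zeta],$$
where $\zeta$ is a primitive $p$-th root of unity.

Let $\mathfrak A$ be the $(p,t)$-completion of $W[[t]][x]$. Give it the Frobenius lift with $\phi(q)=q^p$ and $\phi(x_j)=x_j^p$. The pair $(\mathfrak A,(\xi))$ is a prism, and $\phi$ is finite and faithfully flat. We use the automorphisms
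$$\sigma:q\mapsto q^{1+p},\qquad\gamma_j:x_j\mapsto q^px_j,$$
each of which fixes $W$ and the other variables. They commute with $\phi$, preserve $(\xi)$, and are the identity modulo $\xi$. Applying $\sigma$ to $q^p-1=t\xi$ shows that $\sigma$ acts on $(\xi)/(\xi^2)$ by $1+p$.

Let $\Delta$ be the value on $(Y,E)$ of derived prismatic cohomology $Z\mapsto R\Gamma_\Delta(Z_{W[\zeta]}/\mathfrak A)$. It has a semilinear Frobenius $\varphi$, and semilinear actions of $\sigma$ and the $\gamma_j$ that commute with $\varphi$. Write $\overline\Delta=\Delta/\xi$ and $\Delta^{(1)}=\phi^*\Delta$. Let $\Phi:\Delta^{(1)}\to\Delta$ be the linearization of $\varphi$.

We use three functorial comparison theorems.

**(P1) Hodge–Tate comparison** [BS, Construction 7.6; BL, §4.1]. The complex $\overline\Delta$ has an exhaustive increasing filtration $(U_n)_{n\ge0}$ with
$$U_n/U_{n-1}\simeq\operatorname{gr}^n\mathrm{dR}\otimes_W\big((\xi)/(\xi^2)\big)^{\otimes-n}.$$
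Thus $\sigma$ acts on this quotient by $(1+p)^{-n}$. Also $U_0=\mathcal C\otimes_WW[\zeta]$, and the $\gamma_j$ act trivially on $U_0$.

**(P2) Nygaard filtration** [BS, §15; BL, §5.1]. The complex $\Delta^{(1)}$ has a decreasing filtration $\mathcal N^\bullet$, which is a filtered module over $(\mathfrak A,\xi^\bullet)$. The map $\Phi$ is a filtered map $\mathcal N^\bullet\to\xi^\bullet\Delta$. On $\operatorname{gr}^n$, the map $\Phi/\xi^n$ is an isomorphism $\operatorname{gr}^n_{\mathcal N}\simeq U_n$ followed by $U_n\to\overline\Delta$.

**(P3) Filtered de Rham comparison.** Let $\mathcal S$ be the $p$-completed divided power envelope of $(\xi)\subset W[[t]]$, with its divided power filtration. There is a filtered isomorphism
$$(\Delta^{(1)},\mathcal N^\bullet)\ \widehat\otimes^L_{(W[[t]],\xi^\bullet)}\ \mathcal S\ \simeq\ \mathrm{dR}\ \widehat\otimes_W\ \mathcal S.\tag{4.1}$$
On the right, $\gamma_j$ acts by the substitution
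$$z_j\longmapsto z_j+t\xi x_j,\tag{4.2}$$
and fixes the forms on $Y$, the other $z_l$, and $\mathcal S$.

Here is how (P3) follows from the literature. For a prism with $p$-torsion-free quotient, Li and Liu identify the left side of (4.1) with Hodge-filtered derived de Rham cohomology relative to the prism, functorially in the prism [LL, Theorems 1.5 and 1.8]. Their isomorphism is constructed locally in [LL, §§3–4], so it extends from smooth algebras to derived prismatic cohomology by left Kan extension.

For $Z=E_I$, the map $Z_{W[\zeta]}\to\operatorname{Spec}A[q]$ is a local complete intersection morphism of $\mathbb Z_p$-flat schemes. Its $p$-completed derived de Rham complex is therefore the filtered divided power de Rham complex of an embedding [Bh1, Theorem 3.27; Ill, VIII.2.2.8]. Use the graph embedding in $Z\times_W\operatorname{Spec}A[q]$. Its ideal is generated by the regular sequence $\xi,z_1,\dots,z_N$, so the resulting complex is $\Omega^\bullet_Z\langle z\rangle\widehat\otimes\mathcal S$. The embedding is functorial in $Z$ and equivariant for $1\times\gamma_j$. This gives (4.1) and (4.2).

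### 4.2. Degeneration

Write $\mathsf H^i$ for local cohomology at $(p,t,x_1-1,\dots,x_N-1)$. This closed point is preserved by $\phi$, $\sigma$ and the $\gamma_j$. On complexes over $\mathfrak A/\xi^n$ we have $\mathsf H^i=H^i_{\mathfrak m}$.

**Lemma 4.1.** *For all $i$ and $n$:*

1. *The map $\mathsf H^i(U_n)\to\mathsf H^i(\overline\Delta)$ is injective, and both groups are $p$-divisible.*
2. *The map $\mathsf H^i(\Delta/\xi^n)\to\mathsf H^i(\overline\Delta)$ is surjective for $n\ge1$.*
3. *The map $\Phi:\mathsf H^i\big((\Delta^{(1)}/\mathcal N^n)/p\big)\to\mathsf H^i\big(\Delta/(p,\xi^n)\big)$ is injective.*

*Proof.* (1) We use a weight argument, in the spirit of the Sen operator of Drinfeld and Bhatt–Lurie [BL]. By (P1), the operator
$$\prod_{l<n}\big(\sigma-(1+p)^{-l}\big)$$
kills $\mathsf H^{i+1}(U_{n-1})$. It acts on $\mathsf H^i(U_n/U_{n-1})$ by a nonzero element of $\mathbb Z_p$. This action is surjective by Proposition 3.1(1).

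The connecting map $\mathsf H^i(U_n/U_{n-1})\to\mathsf H^{i+1}(U_{n-1})$ commutes with $\sigma$, so it is zero. Assertion (1) follows by induction and passage to the colimit.

(2) For $a<b$, consider the connecting map
$$\beta:\mathsf H^i(\operatorname{gr}^a_{\mathcal N})\to\mathsf H^{i+1}(\mathcal N^{a+1}/\mathcal N^b).$$
The corresponding map for $\mathrm{dR}\widehat\otimes\mathcal S$ is zero by Proposition 3.1(2). Indeed, $\mathcal S/\operatorname{Fil}^b$ has a finite $W$-basis adapted to its filtration.

On graded pieces, (4.1) is base change from a polynomial algebra on $\xi$ to the divided power algebra on $\xi$. So in each fixed filtration degree, the cone of $\Delta^{(1)}\to\mathrm{dR}\widehat\otimes\mathcal S$ is killed by a power of $p$. Hence a power of $p$ kills $\beta$. Its source is $p$-divisible by (1) and (P2), so $\beta=0$.

Any class in $\mathsf H^i(\overline\Delta)$ comes from $\mathsf H^i(U_a)=\mathsf H^i(\operatorname{gr}^a_{\mathcal N})$ for some $a$. Since $\beta=0$, it lifts to $\mathcal N^a/\mathcal N^{a+n}$. Applying $\Phi/\xi^a$ lifts it to $\Delta/\xi^n$.

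(3) By the vanishing of $\beta$ and by (2), the groups $\mathsf H^i(\Delta^{(1)}/\mathcal N^n)$ and $\mathsf H^i(\Delta/\xi^n)$ have finite filtrations with graded pieces $\mathsf H^i(U_a)$ and $\mathsf H^i(\overline\Delta)$ respectively, for $0\le a<n$. By (1), both groups are $p$-divisible and $\Phi$ is injective between them.

If a complex $L$ has $p$-divisible local cohomology in every degree, then $\mathsf H^i(L/p)=\mathsf H^{i+1}(L)[p]$. This proves (3). ∎

**Lemma 4.2.** *Each $\mathsf H^i(\Delta/\phi^n(\xi))$ is $p$-divisible. Moreover, the $k[[t]]$-module*
$$M=\varprojlim_a\mathsf H^i\big(\Delta/(p,t^a)\big)$$
*is $t$-torsion-free and satisfies $M/t^aM=\mathsf H^i(\Delta/(p,t^a))$.*

*Proof.* By Lemma 4.1(2), the maps $\xi:\Delta/\xi^n\to\Delta/\xi^{n+1}$ are injective on every $\mathsf H^i$. The colimit of these groups is $\mathsf H^{i+1}(\Delta)$. So $\mathsf H^i(\overline\Delta)\to\mathsf H^{i+1}(\Delta)$ is injective for all $i$.

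It follows that $\xi$ is surjective on every $\mathsf H^i(\Delta)$, with kernel $\mathsf H^{i-1}(\overline\Delta)$. This kernel is a $p$-divisible $W[\zeta]$-module, so it is $t$-divisible.

The elements $\xi,t$ generate the maximal ideal of $W[[t]]$. Their Koszul complex gives $\operatorname{Ext}^1_{W[[t]]}(k,\mathsf H^i(\Delta))=0$. Since $\mathsf H^i(\Delta)$ is $(p,t)$-power torsion, it is an injective $W[[t]]$-module.

Consequently, for coprime nonunits $g,h\in W[[t]]$, the group $\mathsf H^i(\Delta/g)=\mathsf H^{i+1}(\Delta)[g]$ is $h$-divisible. Taking $(g,h)=(\phi^n(\xi),p)$ gives the first assertion. Taking $(g,h)=(p,t)$ gives
$$\mathsf H^i(\Delta/(p,t^a))=\mathsf H^{i+2}(\Delta)[p,t^a],$$
with transition maps given by multiplication by $t$. So $M$ is the Tate module of a divisible torsion $k[[t]]$-module. This gives the second assertion. ∎

### 4.3. One application of Frobenius

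Fix $i$, and let $v$ be the $t$-adic order on $M$. The $\gamma_j$ act $k[[t]]$-linearly on $M$. They commute with $\varphi$, and $\varphi(tm)=t^p\varphi(m)$.

**Lemma 4.3.** *Let $0\ne m\in M$. Suppose that $v((\gamma_j-1)m)\ge v(m)+2$ for all $j$. Then*
$$v(\varphi m)<p\,v(m)+c(p-1).$$

*Proof.* Since $M$ is torsion-free, we may divide by a power of $t$ and assume $v(m)=0$. Let $m'=1\otimes m$, viewed as a compatible system of classes in the groups $\mathsf H^i(\Delta^{(1)}/(p,t^a))$.

The class $m'$ is nonzero modulo $t$, because Frobenius on $k[x]$ is faithfully flat. It is $\gamma_j$-invariant modulo $t^{2p}$, because $m$ is invariant modulo $t^2$.

Put $T=k[t]/t^{p+1}$. Since $p\ge3$, the ideal $\xi T$ has square zero. Give it the divided powers that vanish in degrees at least two. This defines a map $\mathcal S\to T$. Base changing the underlying complexes in (4.1) gives
$$\mathsf H^i\big(\Delta^{(1)}/(p,t^{p+1})\big)=H^i_{\mathfrak m}(\mathrm{dR}/p)\otimes_kT.$$
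By (4.2), $\gamma_j$ sends $z_j^{[n]}$ to $z_j^{[n]}+t^px_jz_j^{[n-1]}$ over $T$. Thus
$$\gamma_j=1+t^px_j\nabla_j$$
on the complex. The same formula holds on local cohomology, as one sees from the Čech complex on the invariant elements $x_l^p-1$.

Let $m_0\ne0$ be the constant term of $m'$. Invariance gives $x_j\nabla_jm_0=0$. Since $x_j\notin\mathfrak m$, the class $m_0$ is horizontal. By Proposition 3.1(3), it has nonzero image in $H^i_{\mathfrak m}((\mathrm{dR}/\operatorname{Fil}^c)/p)$.

The map $\Delta^{(1)}\to\mathrm{dR}/p$ induced by $\mathcal S\to k$ is a map of filtered modules. So $m'$ has nonzero image in $\mathsf H^i((\Delta^{(1)}/\mathcal N^c)/p)$. By Lemma 4.1(3), $\varphi m=\Phi m'$ is nonzero in
$$\mathsf H^i\big(\Delta/(p,\xi^c)\big)=M/t^{c(p-1)}M.\qquad∎$$

### 4.4. Proof of Theorem 2.1

Let $A_0$ be the $p$-completion of $W[\zeta_{p^\infty}][x^{1/p^\infty}]$. It is the perfectoid ring attached to the perfection of $(\mathfrak A,(\xi))$. By (F1) and prismatic base change,
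$$\mathcal C_0:=\mathcal O_{A_0}(Y,E)=\Big(\varinjlim_\varphi\Delta/\phi^n(\xi)\Big)^\wedge.$$
By Lemma 4.2, every $H^i_{\mathfrak m}(\mathcal C_0)$ is $p$-divisible, and
$$H^i_{\mathfrak m}(\mathcal C_0/p)=\varinjlim_\varphi M/t^{(p-1)p^n}M.\tag{4.3}$$

Let $0\ne\eta\in H^{i+1}_{\mathfrak m}(\mathcal C)$ with $p\eta=0$. We claim that
$$(\zeta-1)^{p-1-c}\,\eta\ne0\quad\text{in }H^{i+1}_{\mathfrak m}(\mathcal C_0).\tag{4.4}$$

Choose $\bar\eta\in H^i_{\mathfrak m}(\mathcal C/p)$ with Bockstein $\eta$. Lemma 4.1(1) gives an injection
$$H^i_{\mathfrak m}(\mathcal C/p)\otimes_kk[t]/t^{p-1}=\mathsf H^i(U_0/p)\hookrightarrow M/t^{p-1}M.$$
Lift the image of $\bar\eta$ to $m\in M$. Then $v(m)=0$, because $t^{p-2}\bar\eta\ne0$. Also $(\gamma_j-1)m\in t^{p-1}M$, because $\gamma_j$ acts trivially on $U_0$.

We show by induction that
$$v(\varphi^nm)\le c(p^n-1).\tag{4.5}$$
This holds for $n=0$. If it holds for $n$, then
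$$v\big((\gamma_j-1)\varphi^nm\big)\ge(p-1)p^n\ge cp^n\ge v(\varphi^nm)+2.$$
So Lemma 4.3 applies and gives
$$v(\varphi^{n+1}m)<pc(p^n-1)+c(p-1)=c(p^{n+1}-1).$$

By (4.5), for every $n$ we have
$$v\big(\varphi^n(t^{p-1-c}m)\big)\le(p-1)p^n-c<(p-1)p^n.$$
Thus $t^{p-1-c}\bar\eta$ is nonzero in the colimit (4.3). The Bockstein of $\mathcal C_0$ is injective, since $H^i_{\mathfrak m}(\mathcal C_0)$ is $p$-divisible. This proves (4.4). The map $A_0\to A_\infty$ is $p$-completely faithfully flat, so (4.4) also holds in $H^{i+1}_{\mathfrak m}(\mathcal C_\infty)$.

Finally, let $\varpi$ be a uniformizer of $V$. If the map of Theorem 2.1 has a nonzero kernel, that kernel contains a nonzero element killed by $\varpi$. Since $V/p=k[\varpi]/\varpi^e$, this element has the form $\eta\otimes\varpi^{e-1}$ with $\eta\ne0$ and $p\eta=0$. The hypothesis $ce\le p-1$ says that
$$1-\frac1e\le1-\frac c{p-1}.$$
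So $\varpi^{e-1}$ divides $(\zeta-1)^{p-1-c}$ in $V^+$. This contradicts (4.4). ∎

## 5. Proofs of the main theorems

For Theorem A we may assume that $k$ is algebraically closed, by faithfully flat base change. Present $R$ as $\Lambda[x_1,\dots,x_N]/J$, and shrink so that $R$ is $\Lambda$-flat. Let $\mathfrak m\subset W[x]$ be the contraction of $\mathfrak n$.

By (F2), $R_\infty=\mathcal O_{A_\infty}(\operatorname{Spec}R_W)$ is a perfectoid $R_V$-algebra. Its $p$-completed localization at $\mathfrak n$ is a perfectoid $(R_V)_{\mathfrak n}$-algebra. This operation changes neither local cohomology nor tensor products with $\mathfrak n$-power torsion modules. So it suffices to work with $R_\infty$.

### 5.1. Proof of Theorem A(1)

Add a variable if necessary, so that $J_K\ne0$. Choose a projective log resolution $Y_K\to\mathbb A^N_K$ of $\operatorname{Spec}R_K$ that is an isomorphism over its complement. Let $E_K$ be the reduced inverse image of $\operatorname{Spec}R_K$.

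Schwede's criterion [Sch] says that $R_K$ is Du Bois if and only if $R_K\to R\Gamma(E_K,\mathcal O)$ is an isomorphism. Since $R\Gamma(Y_K,\mathcal O)=K[x]$, we get $J_K\simeq\mathcal C_K$. Spread this out and apply Theorem 2.1.

Every $E_I$ with $I\ne\emptyset$ maps to $\operatorname{Spec}R$. Functoriality therefore gives a map $\ker(A_\infty\to R_\infty)\to\mathcal C_\infty$, and a commutative square
$$\begin{array}{ccc}
H^i_{\mathfrak m}(R_V)&\longrightarrow&H^{i+1}_{\mathfrak m}(J_V)=H^{i+1}_{\mathfrak m}(\mathcal C)\otimes_WV\\
\downarrow&&\downarrow\\
H^i_{\mathfrak m}(R_\infty)&\longrightarrow&H^{i+1}_{\mathfrak m}(\mathcal C_\infty).
\end{array}$$
For $i\le N$ the top map is injective, because $H^i_{\mathfrak m}(V[x])=0$. For $i>N$ its source is zero. The right map is injective by Theorem 2.1. Hence the left map is injective. ∎

### 5.2. Proof of Theorem A(2)

The statement is local. So we may assume that $X=\operatorname{Spec}R_K$ is integral of dimension $d$, and that
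$$r(\operatorname{div}\theta+\Theta)=\operatorname{div}h$$
for a nonzero rational $d$-form $\theta$, a rational function $h$, and some $r\ge1$. Let $\omega_K$ be the canonical module of $R_K$, viewed as the module of rational $d$-forms regular in codimension one.

Adjoin a root $g=h^{1/r}$ to the function field, and let $n$ be the degree of this extension. Choose a smooth $Y_K$, projective over $X$, with this function field and such that $\operatorname{div}(\theta/g)$ has simple normal crossings support. Since $(X,\Theta)$ is log canonical, $\theta/g$ has at most simple poles [KM, Proposition 5.20]. Let $E_K$ be its polar divisor.

Define
$$L_K=\{\alpha\in\omega_K:\ g\alpha/\theta\in H^0(Y_K,\mathcal O(-E_K))\}.$$
We claim that $\omega_K/L_K$ is supported in codimension at least two.

For $0\ne\alpha\in\omega_K$, the function $(g\alpha/\theta)^r$ has divisor $r(\operatorname{div}\alpha+\Theta)$ on $X$. So $g\alpha/\theta$ is regular on $Y_K$ and vanishes over $\operatorname{Supp}\Theta$. On the other hand, $\theta^r/h$ is regular on the smooth locus of $X\setminus\operatorname{Supp}\Theta$. So every component of $E_K$ lies over $\operatorname{Supp}\Theta$ or over the singular locus of $X$. This proves the claim.

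Consider the maps
$$L_K\xrightarrow{\ g/\theta\ }\mathcal C_K\xrightarrow{\ \theta/g\ }R\Gamma(Y_K,\omega_{Y_K})=H^0(Y_K,\omega_{Y_K})\xrightarrow{\ \operatorname{Tr}\ }\omega_K,\tag{5.1}$$
where the equality is Grauert–Riemenschneider vanishing. The composite is $n$ times the inclusion.

Spread out these data over $\Lambda$. By generic freeness, we may shrink so that:

- $n$ is invertible in $\Lambda$;
- the modules $\omega$, $\omega/L$ and all $\operatorname{Ext}^j_{\Lambda[x]}(\omega,\Lambda[x])$ are $\Lambda$-flat;
- the fibres of $\operatorname{Spec}R$ have dimension at most $d$, and those of $\operatorname{Supp}(\omega/L)$ have dimension at most $d-2$;
- $\operatorname{Ext}^{N-d}_{\Lambda[x]}(\omega,\Lambda[x])\simeq R$.

The last isomorphism holds over $K$ because $R_K$ is normal.

Base change to $V$. By the dimension bound and local duality,
$$H^{d+1}_{\mathfrak m}(L_V)=H^{d+1}_{\mathfrak m}(\omega_V)=:\mathbb E_R$$
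is the injective hull of the residue field of $(R_V)_{\mathfrak n}$. By (5.1), it injects into $H^{d+1}_{\mathfrak m}(\mathcal C)\otimes_WV$. By Theorem 2.1, it therefore injects into $H^{d+1}_{\mathfrak m}(\mathcal C_\infty)$.

All the $E_I$, including $Y$, are $R$-schemes. So $\mathcal C_\infty$ is a complex of $R_\infty$-modules, and $L_V\to\mathcal C_\infty$ factors through $L_V\otimes^L_{R_V}R_\infty$. Since $d+1$ is the top degree of $R\Gamma_{\mathfrak m}(L_V)$,
$$H^{d+1}_{\mathfrak m}(L_V\otimes^L_{R_V}R_\infty)=\mathbb E_R\otimes_{R_V}R_\infty.$$
Thus $\mathbb E_R\to\mathbb E_R\otimes_{R_V}R_\infty$ is injective. This is the standard criterion for purity over a Noetherian local ring. ∎

### 5.3. Proof of Theorem B

We need a variant of [IY, Proposition 5.3].

**Lemma 5.1.** *Let $R$ be a Noetherian $\mathbb N$-graded ring whose localizations at all maximal ideals containing $p$ are perfectoid pure. Then $\operatorname{Proj}R$ is perfectoid split, and so is its base change to any localization of $R_0$.*

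*Proof.* Choose pure maps $R_{\mathfrak n}\to B_{\mathfrak n}$ with $B_{\mathfrak n}$ perfectoid, and put $B=R[1/p]\times\prod_{\mathfrak n}B_{\mathfrak n}$. Then $R\to B$ is pure, as one checks at each maximal ideal. Every localization of $B$ has perfectoid $p$-completion. Both properties persist after localizing $R_0$.

By purity, $R\to B$ is a filtered colimit of split maps of $R$-modules. Put $U=\operatorname{Spec}R\setminus V(R_+)$. The map $u:U\to\operatorname{Proj}R$ is affine, and $\mathcal O_{\operatorname{Proj}R}$ is the degree zero summand of $u_*\mathcal O_U$. So $U\times_{\operatorname{Spec}R}\operatorname{Spec}B\to\operatorname{Proj}R$ has the required properties. ∎

For Theorem B(2), let $R$ be the section ring of an ample line bundle on $X$. The cone over $(X_K,\Theta)$ is a log canonical pair [Kol, Lemma 3.1]. Apply Theorem A(2), and then apply Lemma 5.1 to $R_V$.

For Theorem B(1), work on one component of $S$. Shrink it so that it is affine, $X$ has a relatively ample line bundle $\mathcal L$, and $\omega_{X/\mathbb Z}$ is torsion. The ring $R=\bigoplus_{n\ge0}H^0(X,\mathcal L^n)$ is finitely generated over $\mathbb Z$.

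The ring $R_{\mathbb Q}$ is normal, $\mathbb Q$-Gorenstein and log canonical. Indeed, the total space of $\mathcal L^{-1}$ is a log resolution whose exceptional divisor has discrepancy $-1$.

Apply Theorem A(2) with $\Lambda=\mathbb Z$ and $V=\mathbb Z_p$. For all large $p$, it shows that $R$ is perfectoid pure at every maximal ideal containing $p$. By Lemma 5.1, $X\times_S\operatorname{Spec}\mathcal O_{S,\mathfrak p}$ is perfectoid split for every closed point $\mathfrak p$ outside finitely many fibres of $S\to\operatorname{Spec}\mathbb Z$. ∎

### 5.4. Proof of Theorem C

Choose $r$ divisible by all multiplicities of $\operatorname{div}f$ on a log resolution, and invert $r$ in $\Lambda$. The ideal $\mathcal J(f^s)$ is constant on each interval $[(a-1)/r,a/r)$, and $\mathcal J(f^{s+1})=f\mathcal J(f^s)$. So after shrinking, all these ideals commute with base change.

The inclusion $\tau_+(f^s)\subset\mathcal J(f^s)\widehat A$ is known. It follows from the description of $\tau_+$ as an intersection of trace images over alterations [BMP1, §4]; compare [MaS, Theorem 6.21].

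We prove the reverse inclusion. By definition $f\tau_+(f^s)\subset\tau_+(f^{s+1})$, so we may assume $s<1$. We may also assume that $k$ is algebraically closed. Indeed, the residue field extension is faithfully flat and extends to absolute integral closures, so the kernel defining $\tau_+$ injects into the corresponding kernel over $\bar k$.

As in [BJ+, §2.1], we use a cyclic cover. Put
$$R'=\Lambda[x][g]/(g^r-f).$$
Let $Y_K\to\operatorname{Spec}R'_K$ be a projective resolution on which $E_K=(\operatorname{div}g)_{\rm red}$ has simple normal crossings. Let $1\le a\le r$ be such that $(a-1)/r\le s<a/r$.

**Step 1: trace maps.** Let $h\in\mathcal J(f^s)_K$. Then $h\in\mathcal J(f^{s'})_K$ for all $s'<a/r$. Write $dx=dx_1\wedge\dots\wedge dx_N$. The valuative description of multiplier ideals and the ramification formula give
$$\operatorname{ord}_G(h\,dx)+1>s'\operatorname{ord}_G(f)$$
for every prime divisor $G$ of $Y_K$. Letting $s'$ tend to $a/r$ shows that $h\,dx/g^a$ is a section of $\omega_{Y_K}(E_K)$. Thus the composite
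$$K[x]\xrightarrow{\ g^a\ }\mathcal C_K\xrightarrow{\ h\,dx/g^a\ }R\Gamma(Y_K,\omega_{Y_K})\xrightarrow{\ \operatorname{Tr}\ }K[x]\,dx\tag{5.2}$$
is multiplication by $rh\,dx$.

Spread out (5.2) for the finitely many $a$ and for finite sets of generators $h$. Take $c$ from Theorem 2.1 for this single pair $(Y,E)$.

**Step 2: passage to $B$.** By Bhatt's theorem [Bh2], $B$ is a balanced big Cohen–Macaulay algebra over every finite domain extension of $\widehat A$ inside its absolute integral closure. It is also perfectoid. Choose roots of the $x_j$ to make $B$ an $A_\infty$-algebra.

For finite extensions $V'$ of $V$, the local rings $V'[x^{1/p^n}]_{\mathfrak m}$ are regular. So $B$ is faithfully flat over each of them, and hence over their union. By (F1) and Theorem 2.1, the map
$$H^{N+1}_{\mathfrak m}(\mathcal C)\otimes_WV\longrightarrow H^{N+1}_{\mathfrak m}\big(\mathcal O_B(Y,E)\big)\tag{5.3}$$
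is injective.

**Step 3: a factorization.** Since $g$ vanishes on $E$, the map $g^a:V[x]\to\mathcal O_B(Y,E)$ factors through
$$J'=\operatorname{fib}\big(\mathcal O_B(\operatorname{Spec}R'_W)\to\mathcal O_B(\operatorname{Spec}R'_W/g)\big).$$
The finite map
$$B[g]/(g^r-f)\to\prod_{\epsilon^r=1}B,\qquad g\mapsto(\epsilon f^{1/r})_\epsilon,$$
is an isomorphism after inverting $g$. By (F2) and (F3),
$$J'=\prod_{\epsilon^r=1}\ker\big(B\to(B/f)_{\rm perfd}\big).$$
Each factor contains every positive rational power of $f$, because perfectoid rings are reduced. Therefore
$$g^a=f^s\cdot\big(\epsilon^af^{a/r-s}\big)_\epsilon\in f^sJ'.$$
So $g^a:V[x]\to\mathcal O_B(Y,E)$ factors through $f^s:V[x]\to B$.

**Step 4: conclusion.** Suppose $\eta\in H^{N+1}_{\mathfrak m}(V[x])$ satisfies $f^s\eta=0$ in $H^{N+1}_{\mathfrak m}(B)$. By Step 3 and the injectivity of (5.3), we have $g^a\eta=0$ in $H^{N+1}_{\mathfrak m}(\mathcal C)\otimes_WV$. By (5.2), $h\eta=0$ for every generator $h$ of $\mathcal J(f^s)$. Hence $\mathcal J(f^s)\widehat A\subset\tau_+(f^s)$.

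For the last assertion, only finitely many ideals $\mathcal J(f^s)$ occur with $s<1$. For large $p$, each of them is trivial at $(p,x_1,\dots,x_N)$ exactly when it is trivial at the origin of $\mathbb A^N_{\mathbb Q}$. So $\operatorname{ppt}(f)=\operatorname{lct}_0(f)$. ∎
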